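# A distortable Banach space that is not arbitrarily distortable

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $1<\mu<\lambda<\infty$ we construct a separable Banach space that is $\mu$-distortable but not $\lambda$-distortable. We also obtain a non-distortable space containing no copy of $c_0$ or of any $\ell_p$. The construction is a linear version of the tree gluing used in the proof that the Urysohn sphere is oscillation stable.

## 1. Introduction

All spaces are real, and $S_Z$ is the unit sphere of $Z$. An infinite-dimensional Banach space $X$ is *$\lambda$-distortable* if it has an equivalent norm $\nu$ such that

$$\sup\{\nu(x)/\nu(y):x,y\in S_Z\}\ge\lambda$$

for every infinite-dimensional subspace $Z\subset X$. It is *distortable* if this holds for some $\lambda>1$, and *arbitrarily distortable* if it holds for every $\lambda$ [S, OS1].

**Previous results.** James [J1] proved that $c_0$ and $\ell_1$ are not distortable, so neither is any space containing one of them. Milman [Mi] proved that a space containing no $c_0$ or $\ell_p$ has a distortable subspace. Tsirelson's space is $\lambda$-distortable for every $\lambda<2$ (see [OS2]). Schlumprecht [S] constructed the first arbitrarily distortable space, and Odell and Schlumprecht [OS1] proved that $\ell_p$ is arbitrarily distortable for $1<p<\infty$. A space with no arbitrarily distortable subspace must contain an asymptotic $\ell_p$ or $c_0$ space [MT]; see [Ma, OTW] for further restrictions.

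These results left open whether every distortable space is arbitrarily distortable. To my knowledge, the only spaces previously known not to be arbitrarily distortable were those containing $c_0$ or $\ell_1$.

**Theorem.** *For all $1<\mu<\lambda<\infty$ there is a separable Banach space that is $\mu$-distortable but not $\lambda$-distortable.*

**Corollary.** *There is a separable infinite-dimensional Banach space that is not distortable and contains no isomorphic copy of $c_0$ or of $\ell_p$, $1\le p<\infty$.*

These statements concern distortion of the whole space, as defined above. The hereditary form of the question asks for a distortable space of *bounded distortion*, where a single bound holds for all subspaces [OTW, §2.1]. We do not settle that form, nor whether Tsirelson's space is arbitrarily distortable.

**Method.** The main idea comes from the reduction of oscillation stability of the Urysohn sphere to indivisibility, due to Lopez-Abad and Nguyen Van Thé ([N, Chapter 3, §4.2], [LN]). They attach a copy of the target space near every admissible infinite selection of points. The result stays separable because the copies are the branches of the tree of finite selections.

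We select unit vectors from copies of a given space. To each infinite selection we attach a subspace of a Tsirelson space whose ball lies near a fixed multiple of the convex hull of the selected vectors. A norm that is small on the selection is then small on a whole subspace. Iterating, as in James's argument for $\ell_1$, bounds the distortion. Most of the work lies in showing that the resulting space is still distortable.

The norm uses segments as in the James tree space [J2], and a diagonal sum as in [DFJP]. Lemma 6 adapts a type of argument familiar from tree spaces [H, AI]. The distorting norm is the usual one for Tsirelson's space.

Throughout, fix $\theta\in(0,1)$ and $n\in\mathbb N$ such that

$$\mu<\frac1\theta<\lambda,\qquad \frac{n}{c_0+1}>\mu,\quad\text{where } c_0:=\theta n+\sqrt n .$$

(In numerical estimates, $c_0$ always means this constant.)

## 2. Tsirelson sums and averages

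Let $0<\eta<1$ and let $E_1,E_2,\dots$ be Banach spaces. The sum $(\sum E_i)_\eta$ is the completion of the finitely supported sequences under the norm

$$\|z\|=\max\Big\{\sup_i\|z_i\|,\ \eta\sup\sum_{l=1}^k\|P_{G_l}z\|\Big\}.$$

Here $P_G$ is restriction to $G$, and the inner supremum is over finite intervals $k\le G_1<\dots<G_k$. For $E_i=\mathbb R$ this is the Tsirelson space $T_\eta$. It is reflexive and its unit vector basis $(t_i)$ is 1-unconditional [FJ, CS]. In general $\|z\|=\|(\|z_i\|)_i\|_{T_\eta}$.

In any space with a Schauder decomposition, put

$$|z|_M=\sup\sum_l\|P_{G_l}z\|,$$

the supremum being over at most $M$ disjoint finite intervals. We write $y<y'$ for successive supports. In $(\sum E_i)_\eta$ we have

$$\Big\|\sum_{l=1}^k y_l\Big\|\ge\eta\sum_{l=1}^k\|y_l\|\qquad\text{if }k\le y_1<\dots<y_k.\tag{1}$$

Also, if $y_0<\dots<y_n$, and $y_0,\dots,y_{j-1}$ are supported in $[1,M_j]$ for each $j\geq1$, then

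$$\Big\|\sum_{j=0}^n y_j\Big\|\le\max_j\|y_j\|+\eta\sum_{j=1}^n|y_j|_{M_j}.\tag{2}$$

Indeed, if $y_i$ is the first vector met by a family $k\le G_1<\dots<G_k$, then $k\le M_j$ for all $j>i$.

### Typical averages

Fix a free ultrafilter $\mathcal U$ on $\mathbb N$. The letter $p$ always denotes an ultrafilter on a bounded subset of a Banach space. An *average* is a vector

$$x=\frac{u_1+\dots+u_N}{N},$$

where $N$ is chosen along $\mathcal U$, and then $u_1,\dots,u_N$ are chosen along $p$, in this order. Averages $x_1,\dots,x_n$ are chosen one after another.

We write $\lim$ for the iterated ultralimit, with the first variable outermost, and $o(1)$ for a quantity with limit $0$. We write $o(N)$ for a quantity whose ratio to $N$ has limit $0$ when the choices preceding $N$ are fixed.

A statement holds *typically* if its indicator has limit 1. Thus each variable may be required to lie in a large set depending on the earlier variables. A statement true of typical $k$-tuples holds typically for all increasing $k$-subtuples of $(u_1,\dots,u_N)$ at once.

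For a continuous seminorm $\rho$, define

$$m_\rho(p)=\lim\rho(x),\qquad m^*_\rho(p)=\lim\rho(x_1+\dots+x_n).$$

We omit $\rho$ when it is the norm. We track two properties of a space $X$.

* $c(X)$ is the least $c\ge1$ such that $m^*(p)\le c\,m(p)$ for every weakly null $p$.
* $X$ has *property (P)* if every infinite-dimensional closed subspace carries a weakly null $p$ with $m(p)>0$.

Bounded operators preserve weak nullity and commute with averaging. In particular, if an operator from $Z$ to a space with (P) is not strictly singular, then $Z$ carries a weakly null $p$ with $m(p)>0$.

We may always move $p$ to a given dense subspace. Take maps $\pi_k$ into that subspace with $\|\pi_ku-u\|\le1/k$, and replace $p$ by the image of $\mathcal U\otimes p$ under $(k,u)\mapsto\pi_ku$. This changes none of the limits we use.

**Lemma 1.** *(a) Uniformly over intervals $R\subset[1,N]$,*
$$\Big\|\sum_{r\in R}u_r\Big\|\le m(p)|R|+o(N).$$

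*(b) In a space with a Schauder decomposition, let $w_1<\dots<w_N$ be uniformly bounded blocks with $\|\sum_{r\in R}w_r\|\le a|R|+o(N)$ uniformly over intervals $R$. If $M$ is determined before $N$ is chosen, then $|\sum_{r\in R}w_r|_M\le a|R|+o(N)$, also uniformly.*

*Proof.* The sequence $a_k=\lim\|u_1+\dots+u_k\|$ is subadditive, so $a_k/k\to m(p)$. Hence $\max_{k\le N}(a_k-m(p)k)=o(N)$. For fixed $N$ there are only finitely many intervals, which gives (a). For (b), note that $M$ intervals cut at most $2M$ of the blocks. ∎

Suppose the space has a basis and $p$ is weakly null. By the gliding hump argument, the vectors forming $x_1,\dots,x_n$ can typically be replaced by successive blocks. We can do this with error at most $1/N$ for each vector in an average of length $N$. Lemma 1(b) then applies with $a=m(p)$.

**Lemma 2.** *A separable infinite-dimensional space $X$ with (P) is $n/c(X)$-distortable.*

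*Proof.* Embed $X$ isometrically in $C[0,1]$ and use a monotone basis of that space to define $|\cdot|_n$. Then $\|z\|\le|z|_n\le2n\|z\|$.

Given an infinite-dimensional closed subspace, choose a weakly null $p$ on it with $m=m(p)>0$. Lemma 1 gives $\lim|x|_n=\lim\|x\|=m$. Since $x_1,\dots,x_n$ are successive up to $o(1)$,

$$\lim|x_1+\dots+x_n|_n\ge nm,\qquad \lim\|x_1+\dots+x_n\|\le c(X)m .$$

Normalizing $x$ and $x_1+\dots+x_n$ proves the lemma. ∎

**Lemma 3.** *Let $E=(\sum E_i)_\eta$.*

*(a) Let $c\ge1$. If $m^*_\rho(p)\le c\,m_\rho(p)$ for each coordinate seminorm $\rho(z)=\|z_i\|$, then $m^*(p)\le(c+n\eta)m(p)$.*

*(b) Let $Z\subset E$ be closed and infinite-dimensional. Either $Z$ carries a weakly null $p$ with $m(p)>0$, or some $P_{[1,i]}$ is an isomorphism on a finite-codimensional subspace of $Z$.*

*Consequently $c(E)\le\sup_ic(E_i)+n\eta$, and $E$ has (P) if every $E_i$ does. In particular, $T_\eta$ has (P) and $c(T_\eta)\le1+n\eta$.*

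*Proof.* (a) Write $m=m(p)$ and $b_i=\lim_{z\to p}\|z_i\|$. The basis of $T_\eta$ is boundedly complete, so $\sum b_it_i$ converges. Given $\delta>0$, choose $i_0$ with $\|\sum_{i>i_0}b_it_i\|<\delta$, and put $P=P_{[1,i_0]}$.

For each $k>i_0$ we have $\lim\|P_{(i_0,k]}u\|<\delta$. So the vectors $u_r-Pu_r$ occurring in $x_1,\dots,x_n$ are typically within $2\delta$ of successive blocks $w_r$ supported after $i_0$. Within each average, Lemma 1(a) gives

$$\Big\|\sum_{r\in R}w_r\Big\|\le(m+2\delta)|R|+o(N).$$

Let $y_j$ be the average of the blocks belonging to $x_j$. By Lemma 1(b), $|y_j|_{M_j}\le m+2\delta+o(1)$, where $M_j\ge i_0$ bounds all earlier supports.

Put $y_0=P(x_1+\dots+x_n)$. The hypothesis and unconditionality give $\lim\|y_0\|\le c\lim\|Px\|\le cm$. Now (2) yields

$$m^*(p)\le\max(cm,\,m+2\delta)+n\eta(m+2\delta)+2n\delta .$$

Let $\delta\to0$.

(b) If the second alternative fails, there is a weakly null $p$ on $S_Z$ with $\lim\|P_{[1,i]}u\|=0$ for every $i$. Typical $u_1,\dots,u_N$ are then nearly successive and supported after $N$. By (1), $m(p)\ge\eta$.

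Finally, in the second alternative some coordinate projection is not strictly singular on $Z$. This gives the assertion about (P). ∎

## 3. Gluing along a tree

Let $X$ be a separable infinite-dimensional Banach space, and let $0<\varepsilon,\eta<1$. We construct a space $X^+$.

Choose a countable symmetric dense set $S\subset S_X$. For $v\in S$ choose a functional $v^*$ with $\|v^*\|=v^*(v)=1$ and $(-v)^*=-v^*$.

Identify $\mathbb N$ with the tree of finite sequences of positive integers, in such a way that the tree order $\sigma\preceq\tau$ implies $\sigma\le\tau$. For each node $\sigma$ choose a finite set $D_\sigma$ of unit vectors of $T_\theta$ supported on $\{\tau:\tau\preceq\sigma\}$. We require that, for every $\alpha\preceq\sigma$, it contain an $\varepsilon$-net of the unit sphere of

$$\operatorname{span}\{t_\tau:\alpha\preceq\tau\preceq\sigma\}.$$

An *edge* goes from a node, its *source*, to a child of that node. Label the edges $e$ with source $\sigma$ by families $(v_{e,d})_{d\in D_\sigma}\in S^{D_\sigma}$, so that every such family occurs.

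Let $X_{00}$ be the algebraic direct sum $\bigoplus_\sigma(\mathbb R\oplus X^{D_\sigma})$. An element $z$ has scalar coordinates $z_\sigma$ and vector coordinates $z_{\sigma,d}$. Write $\iota_{\sigma,d}:X\to X_{00}$ for the coordinate inclusions. For an edge $e$ with source $\sigma$, define the finite-rank operator

$$B_ez=z_\sigma t_\sigma+\sum_{d\in D_\sigma}v_{e,d}^*(z_{\sigma,d})\,d\ \in T_\theta .$$

A *segment* $I$ is a finite directed path, regarded as a set of edges. Its *domain* is the set of sources of its edges. Segments are *disjoint* if their domains are disjoint. Put

$$Q_I=\sum_{e\in I}B_e,\qquad J_K(z)=\sup\Big(\sum_l\|Q_{I_l}z\|^2\Big)^{1/2},$$

the supremum being over at most $K$ disjoint segments. Thus $J_1\le J_K\le\sqrt K J_1$. Let $X^+$ be the completion of $X_{00}$ under

$$\|z\|=\Big\|\big(J_1(z),\ \varepsilon2^{-1}J_{16}(z),\ \varepsilon2^{-2}J_{16^2}(z),\ \dots\big)\Big\|_{T_\eta}.$$

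It is separable, and

$$J_1(z)\le\|z\|\le J_1(z)+\varepsilon\sup_KJ_K(z),\qquad J_{16^i}(z)\le\frac{2^i}{\varepsilon}\|z\|.\tag{3}$$

Let $A_\sigma(z)$ be the supremum of $\|B_ez\|$ over edges with source $\sigma$. Since all labels occur, convexity and symmetry give

$$A_\sigma(z)=\max\Big\{\Big\|at_\sigma+\sum_da_dd\Big\|:\ |a|\le|z_\sigma|,\ |a_d|\le\|z_{\sigma,d}\|\Big\}.\tag{4}$$

As $A_\sigma\le J_1$, all coordinate maps are contractive. In particular $\|\cdot\|$ is a norm.

We need two computations. First, $J_K(\iota_{\sigma,d}v)=\|v\|$ for all $K$. Hence

$$\|\iota_{\sigma,d}v\|=\kappa\|v\|\quad\text{for a constant }\kappa\in[1,1+\varepsilon].\tag{5}$$

Second, let $y\in T_\theta$ be finitely supported on a *branch*, meaning an infinite path from the root. Regard $y$ as an element of $X_{00}$ through the scalar coordinates. Then $Q_Iy$ is the restriction of $y$ to the domain of $I$, and

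$$J_1(y)=\|y\|_{T_\theta},\qquad J_K(y)\le\frac4\theta\|y\|_{T_\theta}.\tag{6}$$

To see the inequality, note that disjoint segments give successive pieces of $y$. Apply (1) to the last $\lfloor j/2\rfloor$ of the $j$ largest pieces. The $j$-th largest piece therefore has norm at most $3\|y\|_{T_\theta}/(\theta j)$. Now sum the squares.

## 4. The upper bound on distortion

In this section $C$ denotes constants depending only on $\theta$. For a branch $h$, let $W_h$ be the set of vectors it selects. Thus $W_h$ consists of the vectors $\iota_{\sigma,d}v_{e,d}$, where $e$ is an edge of $h$ with source $\sigma$, and $d\in D_\sigma$.

**Lemma 4.** *For each branch $h$ there is an infinite-dimensional subspace $Y_h\subset X_{00}$ whose unit ball lies within $C\varepsilon$ of $\theta^{-1}\operatorname{conv}(W_h\cup\{0\})$.*

*Proof.* Fix an integer $k>1/(\theta\varepsilon)$. Let $Y_h$ be spanned by the indicators of infinitely many successive $k$-element sets of nodes of $h$, all lying after $k$.

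Let $y\in Y_h$ with $\|y\|\le1$. Then $\|y\|_{T_\theta}\le1$, and (1) gives $\|y\|_\infty\le\varepsilon$. Cut $y$ greedily into successive nonzero pieces $y_j$ with $a_j:=\|y_j\|_{T_\theta}\le2\varepsilon$, and with $a_j\ge\varepsilon$ except possibly for the last piece. By (1) there are at most $k$ pieces. By (1) again,

$$\sum_ja_j\le1/\theta .$$

Let $L_j$ be the set of nodes of $h$ from $\min\operatorname{supp}y_j$ to $\sigma_j:=\max\operatorname{supp}y_j$. Choose $d_j\in D_{\sigma_j}$ supported on $L_j$ and within $\varepsilon$ of $y_j/a_j$ in $T_\theta$. By (3) and (6),

$$\Big\|y-\sum_ja_jd_j\Big\|\le C\varepsilon .$$

Let $e_j$ be the edge of $h$ with source $\sigma_j$, and put

$$w_j=\iota_{\sigma_j,d_j}v_{e_j,d_j}\in W_h,\qquad z=\sum_ja_j(d_j-w_j).$$

It remains to show that $\|z\|\le C\varepsilon$.

Consider a segment $I$ whose domain meets $h$. The intersection is an interval of nodes of $h$, with endpoints $\alpha\preceq\omega$. If $L_j$ misses this interval, then $Q_I(d_j-w_j)=0$. If $L_j$ lies in the interval and $\omega\notin L_j$, then $e_j\in I$, and

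$$Q_I(d_j-w_j)=d_j-d_j=0 .$$

Every other $L_j$ contains $\alpha$ or $\omega$. There are at most two such $j$, and each contributes at most $2a_j$. Thus $J_1(z)\le8\varepsilon$.

Also $J_K(z)\le(4/\theta+1)\sum a_j\le C$ for all $K$. Now apply (3). ∎

For a Banach space $E$, let $\mathcal D(E)$ be the set of seminorms $\nu\le\|\cdot\|$ such that

$$\inf_{S_Z}\nu\le\lambda^{-1}\sup_{S_Z}\nu$$

for every infinite-dimensional subspace $Z\subset E$. This condition passes to subspaces. Define

$$\beta(E)=\sup_{\nu\in\mathcal D(E)}\ \inf_{S_E}\nu\ \in[0,1].$$

**Lemma 5.** $\displaystyle\beta(X^+)\le\frac{\beta(X)}{\theta\lambda}+C\varepsilon$.

*Proof.* Let $\nu\in\mathcal D(X^+)$. By (5), each $\iota_{\sigma,d}X$ is isometric to $X$. So for every $(\sigma,d)$ there is $v\in S$ with

$$\nu(\iota_{\sigma,d}v)\le(1+\varepsilon)(\beta(X)+\varepsilon).$$

At each node these choices form the label of an edge. Follow such edges from the root to obtain a branch $h$. The displayed bound then holds throughout $W_h$.

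By Lemma 4, $\nu\le\beta(X)/\theta+C\varepsilon$ on $S_{Y_h}$. Apply the definition of $\mathcal D(X^+)$ to the subspace $Y_h$. ∎

## 5. The gluing preserves the distortion criterion

Let $p$ be a weakly null ultrafilter on the unit ball of $X^+$. We may assume that it lives on the unit ball of $X_{00}$. The *hull* of $u\in X_{00}$ is the finite set consisting of the nodes where $u$ has a nonzero coordinate, together with their predecessors.

For a branch $h$, the operator $Q_h=\sum_{e\in h}B_e$ extends to a contraction $X^+\to T_\theta$. Put

$$b_\sigma=\lim A_\sigma(u),\qquad b_h=\lim\|Q_hu\|.$$

Since $B_e$ has finite rank, $\lim\|B_eu\|=0$ for each fixed edge $e$.

Fix $\delta>0$. By (3) there is $K_\delta$ such that

$$\text{no }u\text{ in the unit ball has }K_\delta\text{ disjoint segments }I\text{ with }\|Q_Iu\|>\delta.\tag{7}$$

Hence only finitely many nodes have $b_\sigma>\delta$. Likewise, only finitely many branches have $b_h>\delta$, because finitely many distinct branches have disjoint tails and their initial parts contribute $o(1)$.

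Let $F$ and $H$ be finite sets containing these nodes and these branches, respectively. Call a segment *free* if its domain misses $F$ and none of its edges lies on a branch in $H$.

**Lemma 6.** *For each $N$, typical $u_1,\dots,u_N$ have the following property: every free segment $I$ satisfies $\|Q_Iu_r\|>3\delta$ for at most two indices $r$.*

*Proof.* It suffices to treat $N=3$. A segment that acts nontrivially on $u_1$ starts in the hull of $u_1$, which is finite. So it is enough to prove the following for each fixed node $\alpha$: for typical $(u,u')$, no free segment $I$ starting at $\alpha$ has both $\|Q_Iu\|>3\delta$ and $\|Q_Iu'\|>3\delta$.

Suppose instead that typical pairs have such a segment $I(u,u')$. Let $g$ be the set of edges that belong to $I(u,u')$ typically. It is a path starting at $\alpha$, possibly empty or infinite.

*Case 1: $g$ is infinite and, for $p$-most $u$, each edge of $g$ lies in $I(u,u')$ for $p$-most $u'$.*

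Then $I(u,u')$ typically follows $g$ until it has left the hull of $u$. If $h$ is the branch containing $g$, it follows that $Q_{I(u,u')}u=Q_hu+o(1)$. Hence $b_h\ge3\delta$ and $h\in H$. This contradicts freeness.

*Case 2: otherwise.*

For $p$-most $u$, the common part of $I(u,u')$ and $g$ is a fixed finite path $g(u)$ for $p$-most $u'$. Split $I(u,u')$ into $g(u)$, the next edge, and a remainder $I'(u,u')$.

The first part contributes $o(1)$ on $u'$. The next edge has a source that depends only on $u$ and lies outside $F$, so it contributes at most $\delta+o(1)$. Thus typically

$$\|Q_{I'(u,u')}u'\|>\delta .$$

We show that, for typical $u_1,\dots,u_{K_\delta},u'$, the remainders $I'(u_i,u')$ are disjoint. This contradicts (7).

If $g$ is infinite, the length of $g(u)$ tends to infinity along $p$. The segments $I(u_i,u')$ then leave $g$ at distinct nodes, so their remainders are disjoint.

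If $g$ is finite, then $g(u)=g$ for $p$-most $u$. The same estimate now also gives $\|Q_{I'(u,u')}u\|>\delta$. The first node of the remainder therefore lies in the hull of $u$, and so equals a fixed node $\tau(u)$ for $p$-most $u'$. By the definition of $g$, no single node equals $\tau(u)$ for $p$-most $u$. Hence the nodes $\tau(u_i)$ are typically distinct siblings, and again the remainders are disjoint. ∎

**Proposition 7.** $c(X^+)\le\max(c(X),c_0)+n\eta$.

*Proof.* Put $c=\max(c(X),c_0)$ and $s=x_1+\dots+x_n$, with $p$ as above. The space $X^+$ embeds diagonally in a Tsirelson sum whose coordinate seminorms are multiples of the $J_K$. By Lemma 3(a), it suffices to prove, for each fixed $K$, that

$$\lim J_K(s)\le c\lim J_K(x).\tag{8}$$

*Step 1: a node.* The scalar coordinate at $\sigma$ tends to zero, and each vector coordinate maps $p$ to a weakly null ultrafilter on $X$. The right side of (4) is monotone and homogeneous in the coordinate norms. Therefore

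$$\lim A_\sigma(s)\le c\lim A_\sigma(x).\tag{9}$$

*Step 2: a branch.* Let $V_h$ be defined like $J_K$, using only segments contained in $h$. Put $a=\lim\|Q_hx\|$. We claim that

$$\lim V_h(s)\le c_0a.\tag{10}$$

Write $x_j=N_j^{-1}\sum_ru_{j,r}$. Typically, an initial part of $h$ splits into consecutive nonempty segments $h_{j,r}$ with the following two properties:

* $u_{j,r}$ vanishes at the nodes of $h$ beyond the domain of $h_{j,r}$;
* $\sum\|B_eu_{j,r}\|\le1/N_j$, the sum being over the edges of $h$ before $h_{j,r}$.

Also, the vectors $Q_hu_{j,r}$ are typically within $1/N_j$ of successive blocks $w_{j,r}$ in $T_\theta$.

For a segment $I\subset h$, let $R_j(I)=\{r:h_{j,r}\subset I\}$ and $s_j(I)=|R_j(I)|/N_j$. At most two of the $h_{j,r}$ are only partly covered by $I$. So, uniformly in $I$,

$$Q_Is=\sum_j\frac1{N_j}\sum_{r\in R_j(I)}w_{j,r}+o(1).$$

Lemma 1 and (2), applied in $T_\theta$, give

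$$\|Q_Is\|\le a\max_js_j(I)+a\theta\sum_js_j(I)+o(1).$$

For a disjoint family of segments, $\sum_Is_j(I)\le1$ for each $j$. Taking $\ell_2$-norms over the family bounds the first term by $a\sqrt n$ and the second by $a\theta n$. This proves (10).

*Step 3: arbitrary segments.* Fix $\delta>0$ and choose $F,H$ as above. Enlarge $F$ so that it is closed under predecessors and the branches in $H$ are pairwise disjoint outside $F$. By Lemma 6, uniformly over free segments,

$$\|Q_Is\|\le3n\delta+o(1).$$

Only finitely many edges have source in $F$ and either end in $F$ or lie on a branch in $H$. Their total contribution on $s$ is $o(1)$. After deleting them, any segment consists of a *core* followed by a free segment, either of which may be empty. The core is a single edge with source in $F$, or a segment of one branch in $H$.

Disjoint segments have disjoint cores. Hence

$$J_K(s)\le\max_{F',H'}\Big(\sum_{\sigma\in F'}A_\sigma(s)^2+\sum_{h\in H'}V_h(s)^2\Big)^{1/2}+3n\delta\sqrt K+o(1),$$

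where $F'\subset F$, $H'\subset H$ and $|F'|+|H'|\le K$.

Conversely, for each such $F',H'$, use one edge at each node of $F'$ and a long segment of each $h\in H'$ starting just outside $F$. These segments are disjoint, so

$$J_K(x)\ge\Big(\sum_{\sigma\in F'}A_\sigma(x)^2+\sum_{h\in H'}\|Q_hx\|^2\Big)^{1/2}-o(1).$$

Combining these inequalities with (9) and (10), and letting $\delta\to0$, proves (8). ∎

**Proposition 8.** *If $X$ has (P), then so does $X^+$.*

*Proof.* Suppose that an infinite-dimensional closed subspace $Z\subset X^+$ carries no weakly null $p$ with $m(p)>0$. Each $J_K$ is equivalent to $J_1$. By Lemma 3(b) we may therefore assume, after passing to a finite-codimensional subspace, that

$$J_1(z)\ge2\gamma\|z\|\qquad(z\in Z)$$

for some $\gamma>0$.

Both $X$ and $T_\theta$ have (P). So all the maps $z\mapsto z_{\sigma,d}$ and all the $Q_h$ are strictly singular on $Z$. Finitely many strictly singular operators can be made simultaneously small on a unit vector in any finite-codimensional subspace. Hence there is a weakly null $p$ on $S_Z$ with $b_\sigma=0$ and $b_h=0$ for all $\sigma$ and $h$.

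Move $p$ to $X_{00}$. Lemma 6 applies with $F=H=\emptyset$ and every $\delta>0$. For each $K$ it gives $\lim J_1(u_1+\dots+u_K)\le2$, and so

$$\lim\|u_1+\dots+u_K\|\le1/\gamma.\tag{11}$$

On the other hand, $\lim J_1(u)\ge2\gamma$, while $u$ is negligible on each fixed finite set of nodes. So typically each $u_r$ has a segment $I_r$ with $\|Q_{I_r}u_r\|>\gamma$ whose domain lies in the hull of $u_r$ and outside the hulls of the earlier vectors. These segments are disjoint. On the domain of $I_r$, the earlier vectors vanish and the later ones are negligible. Thus

$$\lim J_K(u_1+\dots+u_K)\ge\gamma\sqrt K .$$

For $K=16^i$, (3) now gives $\lim\|u_1+\dots+u_K\|\ge\varepsilon\gamma2^i$. This contradicts (11) for large $i$. ∎

## 6. Proofs of the main results

**Proof of the Theorem.** For each integer $L\ge2$ put

$$\varepsilon_L=\frac1L,\qquad\eta_L=\frac1{2n(L+1)}.$$

Start with $T_{\eta_L}$ and apply the operation $X\mapsto X^+$ exactly $L$ times, with parameters $\varepsilon_L,\eta_L$. Call the result $X_L$. Define

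$$\mathfrak X=\Big(\sum_{L\ge2}X_L\Big)_{1/(2n)}.$$

By Lemma 3 and Propositions 7 and 8, each $X_L$ has (P) and

$$c(X_L)\le c_0+(L+1)n\eta_L=c_0+\tfrac12 .$$

By Lemma 3 again, $\mathfrak X$ has (P) and $c(\mathfrak X)\le c_0+1$. Lemma 2 and the choice of $n$ show that $\mathfrak X$ is $\mu$-distortable.

Since $\theta\lambda>1$, iterating Lemma 5 gives

$$\beta(X_L)\le(\theta\lambda)^{-L}+\frac{C}{L\,\big(1-(\theta\lambda)^{-1}\big)}\longrightarrow0 .$$

Suppose an equivalent norm $\nu$ were a $\lambda$-distortion of $\mathfrak X$. After scaling, $b\|\cdot\|\le\nu\le\|\cdot\|$ for some $b>0$. The restriction of $\nu$ to $X_L$ belongs to $\mathcal D(X_L)$, so $\beta(X_L)\ge b$ for every $L$. This is a contradiction. ∎

**Proof of the Corollary.** The construction gives, for each $k$, a separable distortable space $\mathfrak X_k$ with (P) that is not $(1+1/k)$-distortable. Let $E=(\sum_k\mathfrak X_k)_{1/2}$. A distorting norm restricts to a distorting norm with the same constant, so $E$ is not distortable.

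By Lemma 3, $E$ has (P). In $c_0$ and in $\ell_q$, $1<q<\infty$, every weakly null bounded ultrafilter has $m=0$. So none of these spaces embeds in $E$.

Finally, no $\mathfrak X_k$ contains $\ell_1$, by James's theorem. All coordinate projections would therefore be strictly singular on a copy of $\ell_1$ in $E$. By the gliding hump argument, that copy would have an infinite-dimensional subspace isomorphic to a block subspace of $T_{1/2}$. Such a subspace is reflexive, which is impossible in $\ell_1$. ∎
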